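\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\aaa{{\mathfrak a}}
\newcommand\av[1]{\left\langle #1\right\rangle}

\title[A Spatial Stochastic Network at Critical Load]{A Spatial Stochastic Network at Critical Load: Exact Asymptotics for Planar Matchings and Best Fit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Particles of two signs arrive on an interval, and each negative particle removes the nearest positive one on its right. At equal arrival rates, the survivors are the points left over by a maximum upright matching. With $n$ particles of each sign, their number has been known since the 1980s to be of order $\sqrt n(\log n)^{3/4}$. It is proved that the ratio converges to the constant $\aaa$ of a Gaussian variational problem. The same constant gives three other leading terms. Best Fit wastes a space asymptotic to $2^{-3/2}\aaa\sqrt n(\log n)^{3/4}$ on $n$ uniform items. The minimax matching distance between two uniform samples of size $n$ in the unit square is asymptotic to $2^{-1/2}\aaa\, n^{-1/2}(\log n)^{3/4}$. The intensity of the stationary configuration at load $\rho\uparrow1$ is asymptotic to $2^{-1/2}\aaa^2|\log(1-\rho)|^{3/2}/(1-\rho)$.
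\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper deals with a configuration of points of $[0,1]$ which is modified by a random flow of signed particles.
\begin{itemize}
\item A ``$+$'' arriving at $x$ becomes a point of the configuration.
\item A ``$-$'' arriving at $x$ deletes the smallest point of the configuration in $[x,1]$, if there is one, and then leaves.
\end{itemize}
This is the one-sided policy of Robert~\cite{R87,R10}. Locations are uniform, and the load $\rho$ is the ratio of the arrival rates of ``$+$'' and ``$-$''. Four problems are tied to this model.
\begin{enumerate}
\item {\em Stochastic networks.}\\
For $\rho<1$ there is a stationary configuration. It has infinitely many points and is invariant under scaling, see~\cite{R10}. Its mean measure is therefore $\gamma(\rho)\,dy/y$, and $\gamma(\rho)$ measures congestion.
\item {\em Upright matching.}\\
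Take $n$ independent uniform points of each sign in the unit square. A ``$+$'' may be paired with a ``$-$'' lying below it and to its right. Let $U_n$ be the number of ``$+$'' left over by a maximum matching. If the abscissa is read as time, the one-sided policy produces such a matching. See Karp, Luby and Marchetti-Spaccamela~\cite{KLM}.
\item {\em Bin packing.}\\
Items with independent uniform sizes in $(0,1)$ are put in bins of size $1$. Best Fit puts each item in the fullest bin that can hold it, and opens a new bin if there is none. Let $W_n$ be the unused space in the open bins after $n$ items.
\item {\em Local interaction.}\\
For the two samples of item~(2), let $D_n$ be the smallest $r$ such that a perfect matching exists in which all pairs are at Euclidean distance at most $r$. This is the minimax matching problem.
\end{enumerate}

\subsection*{The Critical Load}
The means of $U_n$, $W_n$ and $nD_n$ are of order $\sqrt n(\log n)^{3/4}$. The lower bounds go back to Shor~\cite{Shor}. The upper bounds are due to Leighton and Shor~\cite{LS} and, for upright matching, also to Rhee and Talagrand~\cite{RT}. See~\cite{CGJ,Tal} for surveys, and~\cite{ADKS} for a recent account of bin packing. These proofs lose a constant factor at each scale and do not tell whether the normalized quantities converge. It is shown here that they do, and that one constant governs all of them.

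For an integer $K\ge2$, let $\mathcal H_K$ be the set of continuous functions $\phi$ on $[0,1]$ which are affine between consecutive multiples of $1/K$ and satisfy
\[
\phi(0)=\phi(1)=0,\qqu \int_0^1\phi'(x)^2\,dx\le1 .
\]
Let $G(\phi)$ be the integral of a planar white noise over the signed region between the axis and the graph of $\phi$. Thus $G$ is a centered Gaussian process with $G(0)=0$ and $\E(G(\phi)-G(\psi))^2=\int|\phi-\psi|$. Put
\[
A_K=\E\max_{\phi\in\mathcal H_K}G(\phi).
\]
The limit $\aaa=\lim A_K(\log K)^{-3/4}$ exists in $(0,+\infty)$. The main results of the paper are the following equivalences, the first three holding almost surely and for the means:
\begin{align*}
U_n&\sim \aaa\sqrt n\,(\log n)^{3/4}, &
W_n&\sim\frac{\aaa}{2\sqrt2}\sqrt n\,(\log n)^{3/4},\\
D_n&\sim\frac{\aaa}{\sqrt2}\,\frac{(\log n)^{3/4}}{\sqrt n}, &
\gamma(\rho)&\sim\frac{\aaa^2}{\sqrt2}\,\frac{|\log(1-\rho)|^{3/2}}{1-\rho}\quad(\rho\uparrow1).
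\end{align*}
To the best of our knowledge, none of these four limits was known to exist. No closed form is obtained for $\aaa$, but it is approximated by $A_K$ with a rate.

Each problem amounts to maximizing the total charge of the particles on one side of a curve. Refine the curve step by step, cutting each side into $K$ pieces. Its slope at a random point is then a bounded martingale. A step with standard deviation $s$ yields a charge $\sqrt{2s}\,A_K$ per unit length, up to a relative error of order $(\log K)^{-1/4}$, and this holds both as an upper and as a lower bound. The remaining control problem for the martingale is solved by H\"older's inequality.

\subsection*{Related Work}
The closest work is that of Otto, Palmieri and Wagner~\cite{OPW}, who build on~\cite{LS} and on Ding and Wirth~\cite{DW}. They consider a lattice version of the Gaussian problem above, with the energy as a penalty, and prove that its optimum has a deterministic leading term. The existence of $\aaa$ is essentially their theorem, and the use of shear invariance and concentration to separate scales comes from them. The proof given here does not rely on their results. What is added is the passage to point processes, the constraints on the slope, which change the constant, the treatment of closed curves, and the analysis of the two dynamics.

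Building a curve scale by scale is the method of Ajtai, Koml\'os and Tusn\'ady~\cite{AKT} and of Shor~\cite{Shor}. The comparison of Best Fit with upright matching is also Shor's; Section~\ref{secBF} makes it exact to first order. For matchings with quadratic cost the limiting constant was found by Ambrosio, Stra and Trevisan~\cite{AST}, by a linearization which is not available here.

\subsection*{Outline of the Paper}
Section~\ref{secnot} gives a variational formula for the configuration and a concentration inequality. Section~\ref{secblock} studies one refinement step and the martingale problem. Section~\ref{seccrit} treats the critical load and $U_n$, Section~\ref{secheavy} the intensity $\gamma(\rho)$, and Section~\ref{secBF} Best Fit. Section~\ref{secmm} deals with $D_n$. It uses the symmetry between the two samples, so the matching of one sample to a grid is not covered.

\section{Evolution Equations and Poisson Functionals}\label{secnot}
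\subsection{Probabilistic Model}
The particles are the points of two independent Poisson processes $\Pi^+$ and $\Pi^-$ on $\R^2$, of intensity $1$ except in Section~\ref{secheavy}. The first coordinate is time and the second is location. Let $\xi=\Pi^+-\Pi^-$ and $\xi(u)=\int u\,d\xi$. The configuration at time $t$, when it is empty at time $0$, is denoted by $N_t$. The letter $C$ stands for absolute constants, and other dependences are shown by subscripts.

An arrival preserves the inclusion between two configurations, see~\cite[Lemma~1]{R10}. Hence erasing ``$-$'' particles from the input enlarges $N_t$, and erasing ``$+$'' particles shrinks it.

\subsection{A Variational Formula}
A subset $S$ of a rectangle $R$ is {\em absorbing} if, together with any point, it contains all the points of $R$ which are later and lower in the wide sense. Put
\[
M(R)=\max\{\xi(S):S\subset R\text{ absorbing}\}.
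\]
By Hall's theorem, $M(R)$ is the number of ``$+$'' left over by a maximum upright matching in $R$. Its law depends only on the area $x$ of $R$, and its mean is denoted by $\mu(x)$. The next lemma is classical, see~\cite{KLM}.

\begin{lemma}\label{hall}
For any locally finite input with distinct arrival times,
\[
N_t[0,y]=M([0,t]\times[0,y]).
\]
\end{lemma}
\begin{proof}
Let $q(y)$ and $q'(y)$ be the right-hand side just before and just after an arrival at $x$. They are equal if $y<x$. Let $y\ge x$. A ``$+$'' gives $q'(y)=q(y)+1$. For a ``$-$'', an absorbing set either contains the new point or lies strictly below level $x$, so that $q'(y)=\max(q(y)-1,q(x-))$. The left-hand side obeys the same recursion.
\end{proof}

\subsection{Concentration and Selection}
A functional $\Phi$ of $(\Pi^+,\Pi^-)$ is called {\em $m$-local} if it changes by at most $1$ when a particle is added, and depends only on the particles in a deterministic region which contains at most $m$ particles on average. Part~(b) below is the usual entropy bound on the bias of a selection.

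\begin{lemma}\label{conc}
{\rm(a)} If $\Phi$ is $m$-local and $|\lambda|\le1$, then $\E e^{\lambda(\Phi-\E\Phi)}\le e^{m\lambda^2}$. In particular
\begin{equation}\label{tail}
\P(|\Phi-\E\Phi|\ge x)\le2\exp\left(-\min\left(x^2/4m,\,x/2\right)\right).
\end{equation}
{\rm(b)} Let $(\Phi_\omega)$ be a countable family, where $\Phi_\omega$ is $m_\omega$-local with mean $\overline\Phi_\omega$. Let $c(\omega)$ be costs such that $\sum_\omega e^{-c(\omega)}\le1$. For any random index $\omega$ and any $0<\lambda\le1$,
\begin{equation}\label{select}
\left|\E\left(\Phi_\omega-\overline\Phi_\omega\right)\right|\le\lambda\,\E m_\omega+\E c(\omega)/\lambda .
\end{equation}
\end{lemma}
\begin{proof}
Reveal the particles from left to right. The Doob martingale of $\Phi$ is an integral against the compensated Poisson processes. Its integrand is bounded by $1$ and vanishes outside the region. The exponential formula bounds the logarithm of the Laplace transform by $m(e^{|\lambda|}-1-|\lambda|)\le m\lambda^2$, see also Wu~\cite{Wu}. For~(b), summing over the possible indices gives
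\[
\E\exp\left(\pm\lambda(\Phi_\omega-\overline\Phi_\omega)-\lambda^2m_\omega-c(\omega)\right)\le1,
\]
and Jensen's inequality concludes the proof.
\end{proof}
An integer vector $(k_i)$ of given length will have the cost $2\sum_i\log(2+2|k_i|)$. This is admissible because $\sum_{k\in\mathbb Z}(2+2|k|)^{-2}<1$.

\section{One Refinement Step}\label{secblock}
\subsection{The Gaussian Problem}
A function $\phi\in\mathcal H_K$ satisfies $|\phi|\le1/2$ and $|\phi'|\le\sqrt K$.

\begin{lemma}\label{net}
One has $A_K\le C\sqrt K$. There is a finite set $\mathcal F_K\subset\mathcal H_K$ such that $\log|\mathcal F_K|\le CK\log K$ and $A'_K:=\E\max_{\mathcal F_K}G\ge A_K-C$.
\end{lemma}
\begin{proof}
For the norm $\|\phi'\|_2$, the set $\mathcal H_K$ is a Euclidean unit ball of dimension $K-1$, and $\E(G(\phi)-G(\psi))^2\le\|\phi'-\psi'\|_2$. Its covering number at radius $u\le1$ in the canonical metric of $G$ is thus at most $(3/u^2)^K$. Dudley's entropy bound~\cite[Corollary~2.2.8]{VW} gives $A_K\le C\sqrt K$. For a $K^{-2}$-net $\mathcal F_K$ of the ball, it gives $A_K-A'_K\le C\int_0^{1/K}\sqrt{K\log(3/u^2)}\,du\le C$.
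\end{proof}

\subsection{The Poisson Problem}
The following standard fact will be used, see~\cite[Theorems~2.5.2 and~2.14.1, Sections~2.6 and~3.5]{VW}. Let $\mathcal C_k$ be the class of signed sums of at most $k$ indicator functions of subsets of $[-2,2]^2$, each cut out by at most four half-planes. If $\Pi^\pm$ have intensity $\kappa$, then
\begin{equation}\label{VC}
\E\sup_{u\in\mathcal C_k}\xi(u)^2\le C_k\,\kappa .
\end{equation}
Moreover, as $\kappa\to\infty$, the process $\xi/\sqrt{2\kappa}$ converges in law in $\ell^\infty(\mathcal C_k)$ to white noise, whose paths on $\mathcal C_k$ are uniformly continuous for the $L^2$ distance.

For a function $h$ on an interval, let $\xi[h]$ be the charge of the signed region between the axis and its graph. Let $g$ be affine on an interval $I$ of length $\ell$, let $r>0$, and let $\phi_I$ be $\phi$ transported to $I$. Put
\[
F(g,r)=\max_{\phi\in\mathcal H_K}\xi[g+r\ell\phi_I]-\xi[g],
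\]
and define $F'(g,r)$ in the same way with $\mathcal F_K$. Both depend only on the particles within vertical distance $r\ell/2$ of $g$.

\begin{lemma}\label{block}
For fixed $K$, uniformly in $g$ and $I$, as $r\ell^2\to\infty$,
\[
\E F(g,r)=\sqrt{2r}\,\ell\,(A_K+o(1)),\qquad \E F'(g,r)=\sqrt{2r}\,\ell\,(A'_K+o(1)).
\]
\end{lemma}
\begin{proof}
If $I=[x_0,x_0+\ell]$, the map $(x,y)\mapsto((x-x_0)/\ell,(y-g(x))/r\ell)$ sends $\Pi^\pm$ to Poisson processes of intensity $r\ell^2$. The limit theorem above applies, and~\eqref{VC} gives uniform integrability.
\end{proof}

\subsection{A Martingale Inequality}
\begin{lemma}\label{mart}
Let $(p_b)$ be a martingale in $[-1,1]$ with $p_0=0$. Let $s_b^2$ be the conditional variance of $p_{b+1}-p_b$, and assume that $|p_{b+1}-p_b|\le\sqrt K\,s_b$. Then, for fixed $K$ and uniformly over such martingales,
\[
\sum_{b<J}\E\sqrt{s_b}\le\left(2^{-1/4}+o(1)\right)J^{3/4}\quad\text{as }J\to\infty .
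\]
\end{lemma}
\begin{proof}
Fix $\alpha>1$ and let $\psi(p)=\sqrt{\alpha^2-p^2}$, so that $-\psi''=\alpha^2\psi^{-3}$. Choose $\eta>0$ such that $-\psi''(q)\ge\psi(p)^{-3}$ whenever $p,q\in[-1,1]$ and $|p-q|\le\sqrt K\eta$. Put $v_b=\E\psi(p_b)$ and $\delta_b=v_b-v_{b+1}$. Concavity and Taylor's formula give $2\delta_b\ge\E(s_b^2\psi(p_b)^{-3};s_b\le\eta)$. By H\"older's inequality,
\[
\E\left(\sqrt{s_b};s_b\le\eta\right)\le(2\delta_b)^{1/4}v_b^{3/4}\le\left(2\delta_bv_{b+1}^3\right)^{1/4}+2\delta_b .
\]
Since $\sum\delta_bv_{b+1}^3\le\int_0^\alpha v^3dv=\alpha^4/4$, these terms add up to at most $2^{-1/4}\alpha J^{3/4}+2\alpha$. The steps with $s_b>\eta$ contribute at most $\eta^{-3/2}\sum\E s_b^2\le\eta^{-3/2}$. It remains to let $\alpha$ go to $1$.
\end{proof}

\section{The Configuration at Critical Load}\label{seccrit}
Let $R$ be a square of area $x$, rotated so that its increasing diagonal is $[0,L]\times\{0\}$, with $L=\sqrt{2x}$. An absorbing set can be replaced by the union of the quadrants generated by its particles. Hence $M(R)=\xi(\Delta)+Z_L$, where $\Delta$ is the triangle below the diagonal and
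\[
Z_L=\max\{\xi[h]:h\text{ is $1$-Lipschitz on }[0,L],\ h(0)=h(L)=0\}.
\]
In particular $\mu(x)=\E Z_L$.

In the next two propositions $K$ is fixed and $L\to\infty$. The {\em cells of level $b$} are the $K^b$ consecutive intervals of $[0,L]$ of length $\ell_b=L/K^b$. Let $J$ be the last level such that $\ell_J\ge\sqrt{\log L}$, so that $J\sim\log L/\log K$. Put
\begin{equation}\label{param}
\sigma=K^{-2}J^{-1/2},\qquad\lambda_b=J^{1/4}\sqrt{\log K}\big/\ell_b .
\end{equation}
For large $L$ one has $\lambda_b\le1$ for all $b\le J$. Averages over $[0,L]$ are denoted by $\av{\cdot}$. Numbers $r_I$ attached to the cells $I$ of level $b$ are identified with a step function $r_b$.

\begin{prop}[Upper Bound]\label{upper}
$\displaystyle\limsup_{L\to\infty}\frac{\E Z_L}{LJ^{3/4}}\le2^{1/4}A_K+C\sqrt{\log K}$.
\end{prop}
\begin{proof}
Let $h$ be a maximizer and $h_b$ its linear interpolation at level $b$. Let $s_I$ be the root mean square of $h'_{b+1}-h'_b$ on the cell $I$ of level $b$. For fixed $h$, the slopes $h'_b$ at a uniform point of $[0,L]$ form a martingale as in Lemma~\ref{mart}. Orthogonality of its increments gives
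\begin{equation}\label{energy}
\sum_{b<J}\av{s_b^2}\le1,\qquad\sum_{b<J}\av{s_b}\le\sqrt J .
\end{equation}

\medskip\noindent{\em Rounding.}\\
Define the polygons $g_b$ and $\tilde g_b$ by rounding down the heights of the vertices of $h_b$ to multiples of $\sigma\ell_b$ and of $\sigma\ell_{b+1}$ respectively. Then $g_0=0$, $g_b$ is a function of $\tilde g_b$, and $|\tilde g_b-g_b|\le\sigma\ell_b$. On a cell $I$ of level $b$, the difference $g_{b+1}-\tilde g_b$ vanishes at the endpoints, and its slope has root mean square at most $s_I+2\sigma$. Let $r_I$ be a multiple of $\sigma$ in $[s_I+2\sigma,s_I+3\sigma]$, and let $\omega_b=(\tilde g_b,r_b)$. Then
\[
\xi[g_{b+1}]-\xi[g_b]\le\Phi_{\omega_b}:=\xi[\tilde g_b]-\xi[g_b]+\sum_IF(\tilde g_b|_I,r_I).
\]
For a fixed value of $\omega_b$, this functional is a maximum of charges of signed regions which lie within vertical distance $r_b\ell_b/2$ of $\tilde g_b$. It is therefore $m$-local with $m=2L\ell_b\av{r_b}$. Since $r_I\ell_b^2\ge\sigma\log L\to\infty$, Lemma~\ref{block} shows that its mean is $\sqrt2(A_K+o(1))L\av{\sqrt{r_b}}$.

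\medskip\noindent{\em Costs.}\\
The slopes of $\tilde g_b$ are multiples of $\sigma/K$. Describe $\omega_b$ by $2K^b$ integers: the first slope and the successive differences of slopes, in units of $\sigma/K$, and the numbers $r_I/\sigma$. Write $h'_b=\sum_{c<b}(h'_{c+1}-h'_c)$. The total variation of the term of index $c$, including its first value, is at most $2K^{c+1}\av{s_c}$. Rounding changes each slope by at most one unit. So the average absolute value $\nu_b$ of the $2K^b$ integers satisfies
\[
\nu_b\le\frac K\sigma\sum_{c<b}K^{c+1-b}\av{s_c}+\frac{\av{s_b}}\sigma+3 .
\]
By~\eqref{energy}, $\sum_b\nu_b\le CK^3J$. Concavity of the logarithm, used twice, gives
\begin{equation}\label{cost}
\sum_{b<J}K^{-b}c(\omega_b)\le4\sum_{b<J}\log(2+2\nu_b)\le CJ\log K .
\end{equation}

\medskip\noindent{\em Summation.}\\
Apply~\eqref{select} at level $b$ with $\lambda=\lambda_b$. By~\eqref{energy} and~\eqref{cost}, the errors add up to at most
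\begin{equation}\label{errors}
\E\sum_{b<J}\left(2L\ell_b\lambda_b\av{r_b}+\frac{c(\omega_b)}{\lambda_b}\right)\le CLJ^{3/4}\sqrt{\log K}.
\end{equation}
Lemma~\ref{mart} gives $\sum_b\av{\sqrt{r_b}}\le(2^{-1/4}+o(1))J^{3/4}+J\sqrt{3\sigma}$. The last term is $\sqrt3J^{3/4}/K$, and $A_K\le CK$. Hence
\[
\E\,\xi[g_J]\le LJ^{3/4}\left(2^{1/4}A_K+C\sqrt{\log K}+o(1)\right).
\]

\medskip\noindent{\em The last level.}\\
One has $|h-g_J|\le\ell_J$. The integers $\lfloor h(i\ell_J)/\ell_J\rfloor$ form a walk with steps in $\{-1,0,1\}$. This walk determines a set of area $5L\ell_J$ containing the region between $h$ and $g_J$. There are at most $3^{K^J}$ walks. Apply~\eqref{select}, with $\lambda=1$, to the number of particles in this set. It gives $\E|\xi[h]-\xi[g_J]|\le CL\ell_J$, which is $o(LJ^{3/4})$.
\end{proof}

\begin{prop}[Lower Bound]\label{lower}
$\displaystyle\liminf_{L\to\infty}\frac{\E Z_L}{LJ^{3/4}}\ge2^{1/4}A_K-C\sqrt{\log K}$.
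\end{prop}
\begin{proof}
Fix $0<\eps<1/4$. Starting from $h_0=0$, refine at each level $b\le(1-\eps)J$ as follows. On a cell $I$ where $h_b$ has slope $p$, put
\[
r_I=\frac{1-p^2}{\sqrt{2(J-b)}}\quad\text{if }|p|\le1-\eps,\qquad r_I=0\quad\text{otherwise}.
\]
Add $r_I\ell_b\phi_I$ to $h_b$ on $I$, where $\phi\in\mathcal F_K$ achieves $F'(h_b|_I,r_I)$. The changes of slope are $o(1)$ uniformly, so the result is $1$-Lipschitz for large $L$.

The gain at level $b$ is $\sum_IF'(h_b|_I,r_I)$. For a fixed value of $h_b$ it is $2L\ell_b\av{r_b}$-local. The polygon $h_b$ belongs to a deterministic set of at most $|\mathcal F_K|^{2K^{b-1}}$ elements, so it can be given the cost $CK^b\log K$. Since $\sum_b\av{r_b}\le\sqrt{2J}$, the bound~\eqref{errors} still holds. Lemmas~\ref{conc} and~\ref{block} yield
\[
\E Z_L\ge\sqrt2\,(A'_K+o(1))\,L\sum_{b\le(1-\eps)J}\E\av{\sqrt{r_b}}-CLJ^{3/4}\sqrt{\log K}.
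\]

Let $\psi(p)=\sqrt{1-p^2}$ and $v_b=\E\av{\psi(h'_b)}$. On a cell $I$, the change of slope has mean zero and mean square at most $r_I^2$. As $\psi''=-\psi^{-3}$, Taylor's formula gives
\[
v_{b+1}\ge v_b\left(1-\frac{1+o(1)}{4(J-b)}\right),\quad\text{so that}\quad v_b\ge(1-o(1))\left(\frac{J-b}J\right)^{1/4}.
\]
One has $\sqrt{r_I}\ge(2(J-b))^{-1/4}(\psi(p)-\sqrt{2\eps})$ on every cell. Consequently
\[
\sum_{b\le(1-\eps)J}\E\av{\sqrt{r_b}}\ge\left(2^{-1/4}-C\sqrt\eps-o(1)\right)J^{3/4}.
\]
Let $L\to\infty$, then $\eps\to0$, and use Lemma~\ref{net}.
\end{proof}

\begin{theorem}[The Constant]\label{main}
There is a constant $\aaa\in(0,+\infty)$ such that
\[
\left|A_K(\log K)^{-3/4}-\aaa\right|\le C(\log K)^{-1/4}
\]
for all $K\ge2$, and $\mu(x)\sim\aaa\sqrt x\,(\log x)^{3/4}$ as $x\to\infty$.
\end{theorem}
\begin{proof}
By the two propositions, the lower and upper limits of
\[
\E Z_L\big/\left(2^{1/4}L(\log L)^{3/4}\right)
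\]
are within $C(\log K)^{-1/4}$ of $A_K(\log K)^{-3/4}$, for every $K$. They are therefore finite and equal. Call their value $\aaa$ and take $L=\sqrt{2x}$. Positivity follows from Shor's bound $\liminf\E U_n/(\sqrt n(\log n)^{3/4})>0$, see~\cite{Shor}, because $|\E U_n-\mu(n)|\le2\sqrt n$.
\end{proof}

\begin{corollary}[Profile and Upright Matching]\label{profile}
Almost surely and for the means, for fixed $y>0$,
\[
N_t[0,y]\sim\aaa\sqrt{ty}\,(\log t)^{3/4},\qquad U_n\sim\aaa\sqrt n\,(\log n)^{3/4}.
\]
\end{corollary}
\begin{proof}
If $R$ has area $x$, then $M(R)$ is $2x$-local. By~\eqref{tail},
\begin{equation}\label{dev}
\P(|M(R)-\mu(x)|\ge\eps\mu(x))\le2\exp\left(-c_\eps(\log x)^{3/2}\right)
\end{equation}
for large $x$, with $c_\eps>0$. Apply the Borel--Cantelli lemma at integer times; between them there are eventually $O(\log t)$ arrivals. The variable $U_n$ is distributed as $M(R)$ for $x=n$, conditioned on having $n$ particles of each sign. This event has a probability of order $1/n$, so~\eqref{dev} remains summable under the conditioning.
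\end{proof}

\section{The Stationary Configuration in Heavy Traffic}\label{secheavy}
In this section $\Pi^+$ has intensity $\rho=1-\eps$, and $\mu_\eps(x)$ is the mean of $M(R)$ for an area $x$. By adding ``$+$'' or erasing ``$-$'' with intensity $\eps$, one gets
\[
\mu(\rho x)-\eps x\le\mu_\eps(x)\le\mu(x).
\]
The configuration at time $0$, started empty at time $-T$, increases with $T$ to the minimal stationary configuration $N$ of~\cite{R10}. By Lemma~\ref{hall}, for $0<y'<y\le1$,
\begin{equation}\label{loynes}
\mu_\eps(Ty)-\mu_\eps(Ty')\uparrow\E N(y',y]\quad\text{as }T\to\infty .
\end{equation}
The limit is additive and depends only on $y/y'$, so it equals $\gamma(\rho)\log(y/y')$. By Ces\`aro's lemma, $\gamma(\rho)=\lim\mu_\eps(T)/\log T$.

\begin{theorem}[Heavy Traffic]
As $\rho\uparrow1$,
\[
\gamma(\rho)\sim\frac{\aaa^2}{\sqrt2}\,\frac{|\log(1-\rho)|^{3/2}}{1-\rho}.
\]
\end{theorem}
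\begin{proof}
With $\tau=\aaa\,(2\log(1/\eps))^{3/4}$, the claim is $\gamma\sim\tau^2/4\eps$. Fix $\delta\in(0,1)$.

\medskip\noindent{\em Lower bound.}\\
Take an optimal absorbing subset of $[0,T]\times[0,1-\delta]$, the full rectangle $(T,T+t]\times[0,1-\delta]$, and an optimal absorbing subset of $(T,T+t]\times(1-\delta,1]$. Their union is absorbing, so
\[
\mu_\eps(T+t)-\mu_\eps((1-\delta)T)\ge\mu(\rho\delta t)-\eps t .
\]
Let $T\to\infty$, use~\eqref{loynes}, and choose $t=\delta\tau^2/4\eps^2$. Theorem~\ref{main} gives the inequality $\gamma\,|\log(1-\delta)|\ge(1-o(1))\,\delta\tau^2/4\eps$.

\medskip\noindent{\em Upper bound.}\\
Count time backwards, and let $S$ be an optimal absorbing subset of $[0,T]\times[0,1]$. Put $y_i=(1+\delta)^{-i}$ and $n=\lceil\log T/\log(1+\delta)\rceil$. For $1\le i\le n$, let $T_i$ be the length of the section of $S$ at level $y_i$. Set $t_0=0$ and $t_i=t_{i-1}+k_i/y_i$, where $k_i\ge0$ is the least integer for which $t_i\ge T_i$. By induction, $t_i-T_i\le1/y_i$. Define
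\begin{gather*}
R_i=(t_{i-1},t_i]\times[0,y_i],\qquad B_i=(t_{i-1},t_i]\times(y_i,y_{i-1}],\\
O=\textstyle\bigcup_i\,[t_i-1/y_i,t_i]\times[0,y_i],\qquad O'=(t_n,T]\times[0,y_n].
\end{gather*}
The areas of $R_i$ and $B_i$ are $k_i$ and $\delta k_i$, and those of $O$ and $O'$ are at most $n$ and $1$. The set $S\cup\bigcup_i[0,t_i]\times[0,y_i]$ is absorbing and differs from $S$ only inside $O$. Over $(t_{i-1},t_i]$ it contains $R_i$ and lies in $R_i\cup B_i$. Therefore
\[
\xi(S)\le\Phi_k:=\sum_{i=1}^n\left(\xi(R_i)+M(B_i)\right)+\Pi^-(O)+\Pi^+(O').
\]
For fixed $k=(k_i)$, this functional is $(4\sum k_i+2n+2)$-local, and its mean is at most $\sum(\mu(\delta k_i)-\eps k_i)+n+1$. Apply~\eqref{select} with $\lambda=\theta\eps$, where $\theta>0$ is small. Divide by $n$ and let $T\to\infty$:
\[
\gamma\log(1+\delta)\le C+\sup_{k\ge0}\left(\mu(\delta k)-(1-4\theta)\eps k+\frac{2\log(2+2k)}{\theta\eps}\right).
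\]
For small $\eps$ the bracket is negative when $k>\eps^{-2-\theta}$. For the other values of $k$, Theorem~\ref{main} bounds it by
\[
(1+C\theta)\,\tau\sqrt{\delta k}-(1-4\theta)\eps k+C_\theta\,\eps^{-1}\log(1/\eps).
\]
The last term is $o(\tau^2/\eps)$, and the first two add up to at most $(1+C\theta)\delta\tau^2/4\eps$. Let $\eps$, then $\theta$ and $\delta$, go to $0$.
\end{proof}

\section{Best Fit}\label{secBF}
Let the items arrive at the times of a Poisson process of rate $1$. An item of size $z>1/2$ is {\em large}, and is represented by a ``$+$'' at $1-z$. An item of size $z<1/2$ is {\em small}, and is represented by a ``$-$'' at $z$. This gives the processes $\Pi^\pm$ on $\R_+\times[0,1/2]$, and the configuration $N_t$.

The {\em gap} of a bin is its unused space. At most one bin has a gap larger than $1/2$, since otherwise the more recent of two such bins would not have been opened. An item is {\em extra} if it is put in a bin which already holds two items or more. A large item is {\em diverted} if it does not open a bin. At time $t$, let $n_t$, $B_t$ and $E_t$ be the numbers of items, of bins and of extra items. Let $P_t$ be the configuration of the gaps of those bins whose only item is large, and $|P_t|$ its size.

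\begin{lemma}\label{BF1}
The process $(P_t)$ follows the one-sided policy for the input from which the diverted items and the small extra items are erased. Furthermore,
\begin{equation}\label{count}
|P_t|-E_t\le2B_t-n_t\le|P_t|-E_t+1\le N_t[0,1/2]+1 .
\end{equation}
\end{lemma}
\begin{proof}
Erased items do not change $P$, and a large item which opens a bin adds its ``$+$'' to $P$. Consider a small item $x$ which is not extra. If $P$ has no point above $x$, it is unchanged. Otherwise the item goes to a bin with a gap less than $1/2$ which holds one item. This is a bin of $P$, and it has the smallest gap above $x$.

The number of bins with a single item is $2B_t-n_t+E_t$, and it equals $|P_t|$ or $|P_t|+1$. Finally $|P_t|\le N_t[0,1/2]+E_t$ by Lemma~\ref{hall}.
\end{proof}

\begin{lemma}[Absence of Large Holes]\label{BF2}
If $0\le y'<y<1/2$, then almost surely $P_t(y',y]>0$ for all large $t$.
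\end{lemma}
\begin{proof}
Let $P'$ follow the one-sided policy for the input in which only the diverted items are erased. By monotonicity, $P'_t$ is included in both $P_t$ and $N_t$.

Consider a diverted ``$+$'' at time $u\le t$ and location $s\le y$. Its bin was opened by a small item $x\le s$, at a time $u_0<u$. At that time $P'$ had no point above $x$, so this ``$-$'' deleted nothing in $P'$. Between $u_0$ and $u$ the gap of the bin was at least $1-y$. Any item with size in $(1/2,1-y)$ would have been put in this bin, leaving no room for a second large item. So no such item arrived in $(u_0,u)$. Almost surely, for all large $t$, this implies $u-u_0\le\sqrt t$.

Distinct diverted items go to distinct bins. Hence the ``$+$'' of $[0,t]\times[0,y]$ which are absent from $P'_t$ can be assigned to distinct ``$-$'', each lying lower than its ``$+$'' and arriving at most $\sqrt t$ before it, or after it. Let $\widetilde M_t$ be the value of $M([0,t]\times[0,y])$ when all the ``$-$'' of $\Pi^-$, negative times included, are delayed by $\sqrt t$. Counting particles in an optimal absorbing set gives
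\[
P'_t[0,y]\ge\widetilde M_t-\Pi^-\left((t-\sqrt t,t]\times[0,1/2]\right).
\]
The variable $\widetilde M_t$ has the law of $N_t[0,y]$. By~\eqref{dev} and the Borel--Cantelli lemma, almost surely along integer times,
\[
P_t(y',y]\ge P'_t[0,y]-N_t[0,y']\ge\left(\sqrt y-\sqrt{y'}-o(1)\right)\aaa\sqrt t\,(\log t)^{3/4}.
\]
The $O(\log t)$ arrivals between two integer times are negligible.
\end{proof}

\begin{theorem}[Waste of Best Fit]
Almost surely and for the mean,
\[
W_n\sim\frac{\aaa}{2\sqrt2}\sqrt n\,(\log n)^{3/4}.
\]
\end{theorem}
\begin{proof}
Fix a small $\eta>0$. By Lemma~\ref{BF2}, after some finite random time $t_0$, every item $x\le1/2-2\eta$ finds a gap of $P$ in $[x,x+2\eta]$. Such an item does not open a bin, and it leaves a gap of at most $2\eta$.

Consider a bin opened after $t_0$. Its first item exceeds $1/2-2\eta$, so a diverted item in this bin has a location above $1/2-2\eta$. After the second item the gap is at most $4\eta$, whether or not this item exceeds $1/2-2\eta$. So the extra items of this bin have size at most $4\eta$. Only finitely many bins are opened before $t_0$. Hence there are finitely many extra items larger than $4\eta$, and finitely many diverted items with location at most $1/2-2\eta$.

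Let $S$ be the union of $[0,t]\times[0,4\eta]$ and of an absorbing subset of $[0,t]\times(4\eta,1/2-2\eta]$ which is optimal for the original input. It is absorbing in $[0,t]\times[0,1/2]$. It contains all the extra items and none of the diverted ones, with finitely many exceptions. Lemmas~\ref{hall} and~\ref{BF1} give $|P_t|\ge\xi(S)+E_t-O(1)$. By~\eqref{count}, Corollary~\ref{profile} and the law of the iterated logarithm,
\[
\sqrt{1/2-6\eta}-o(1)\le\frac{2B_t-n_t}{\aaa\sqrt t\,(\log t)^{3/4}}\le\sqrt{1/2}+o(1).
\]
The total size of the items is $n_t/2+O(\sqrt{t\log\log t})$, and $n_t\sim t$. The almost sure statement follows by letting $\eta$ go to $0$.

For the mean, Fatou's lemma gives the lower bound. Relation~\eqref{count} at the $n$th arrival gives $2\E W_n\le\mu(n/2)+\E|n_n-n|+1$, and $\E|n_n-n|\le\sqrt n$.
\end{proof}

\section{Local Interaction: Minimax Matching}\label{secmm}
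\begin{theorem}[Minimax Matching]\label{minimax}
Almost surely and for the mean,
\[
D_n\sim\frac{\aaa}{\sqrt2}\,\frac{(\log n)^{3/4}}{\sqrt n}.
\]
\end{theorem}
The problem is rescaled to $Q=[0,L]^2$ with $L=\sqrt n$. The claim is then that the minimax distance is asymptotic to
\[
\tau=2^{1/4}\aaa\,(\log L)^{3/4}.
\]
An event is called {\em overwhelming} if its complement has probability $O(L^{-c})$ for every $c$. It remains so after conditioning on $\Pi^+(Q)=\Pi^-(Q)=n$.

Fix $0<\eps<1/4$. Cut the plane into {\em boxes} of side $\ell_*\sim(\log L)^{3/5}$, with $L/\ell_*$ an integer. Note that $\ell_*=o(\tau)$. Let $f^\pm$ be the average density of $\Pi^\pm$ on each box. The event $\Omega_0$ that $|f^\pm-1|\le\eps$ on all the boxes within distance $L$ of $Q$ is overwhelming.

\subsection{An Isoperimetric Bound}
A Jordan domain $S\subset Q$ is {\em elementary} if its boundary consists of a piecewise smooth arc or loop $\Gamma$ of length $\Lambda(S)$, followed by a possibly trivial part of $\partial Q$ of length at most $2\Lambda(S)$.

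\begin{prop}\label{iso}
With overwhelming probability, every elementary domain satisfies
\[
\left|\int_S(f^+-f^-)\right|\le(1+\eps)\,\tau\Lambda(S).
\]
\end{prop}
\begin{proof}
By symmetry the absolute value can be dropped. On $\Omega_0$ the integral is at most $|S|\le\min(\Lambda(S)^2,L^2)$, so one may assume that $\tau\le\Lambda(S)\le L^2$.

Orient the boundary positively. Extend $\Gamma$ by pieces which will be retraced, so that its endpoints are corners of boxes. Let $\beta$ be the closing path along $\partial Q$, trivial for a loop. Round the new length of $\Gamma$ up to an integer $\Lambda$, so that $\Lambda=\Lambda(S)+O(\ell_*)$. There are polynomially many choices for $\Lambda$, the endpoints and $\beta$, and one of them is now fixed. Thus $\Gamma$ is a $1$-Lipschitz map from $[0,\Lambda]$ to $Q$ with given endpoints.

For a path $g$ with these endpoints, let $w_g$ be the winding number of $g$ followed by $\beta$, and put
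\[
u_g=\min(\max(w_g,0),1).
\]
The truncation keeps the functionals below local, even when $g$ overlaps itself.

\medskip\noindent{\em Rounding.}\\
Fix $K$, and keep the numbers $J$ and $\sigma$ of Section~\ref{seccrit}. The cells and the averages now refer to $[0,\Lambda]$, with $\ell_b=\Lambda/K^b$, and $\lambda_b$ is given by~\eqref{param}. The last level such that $\ell_b\ge\sqrt{\log L}$ is denoted by $J'$, and $J'\le3J$.

Let $p_b$ be the velocity of the interpolation of $\Gamma$ at level $b$. It is a martingale in the unit disc. Let $s_I$ be the root mean square of $|p_{b+1}-p_b|$ on $I$; then $\sum_b\av{s_b^2}\le1$. Take the starting point as the origin. Define $g_b$ and $\tilde g_b$ as in Proposition~\ref{upper}, by rounding both coordinates of the interior vertices. Let $r_I$ be a multiple of $\sigma$ in $[s_I+3\sigma,s_I+4\sigma]$.

The function $u_{g_{J'}}$ is the indicator of $S$ outside the $\ell_*$-neighborhood of $\Gamma$. This neighborhood meets $O(\Lambda/\ell_*)$ boxes. So, on $\Omega_0$,
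\[
\int_S(f^+-f^-)\le Z+C\Lambda\ell_*,\qquad\text{where } Z=\max_\Gamma\xi(u_{g_{J'}}).
\]
The maximum is over a finite set of polygons, and $Z$ is $C\Lambda^2$-local. By~\eqref{tail} and the inequality $\Lambda\ge\tau$, it is enough to prove that $\E Z\le(1+\eps/2)\tau\Lambda$.

\medskip\noindent{\em One level.}\\
Let $\Gamma$ be a maximizer and $\omega_b=(\tilde g_b,r_b)$. Then
\[
\xi(u_{g_{b+1}})-\xi(u_{g_b})\le\Phi_{\omega_b}:=\max_g\xi(u_g)-\xi(u_{g_b}).
\]
Here $g$ ranges over the polygons with vertices in the rounding lattice which are obtained by adding $r_I\ell_b\phi_I$ to $\tilde g_b$ on each cell. The functions $\phi$ are as in $\mathcal H_K$, but with values in $\R^2$.

Fix the value of $\omega_b$. The function $u_g-u_{g_b}$ is bounded by $1$, and vanishes outside the $r_I\ell_b$-neighborhoods of the sides of $\tilde g_b$. So $\Phi_{\omega_b}$ is $C\Lambda\ell_b\av{r_b}$-local.

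Given the positions of the particles, their signs are independent and symmetric. The contraction principle~\cite[Inequality~(4.20)]{LT} states that, for such signs $\epsilon_i$ and a $1$-Lipschitz map $\chi$,
\[
\E\sup_{t\in T}\sum_i\epsilon_i\chi(t_i)\le\E\sup_{t\in T}\sum_i\epsilon_it_i .
\]
Thus $\E\max\xi(u_g)\le\E\max\xi(w_g)$. Winding numbers are additive, so $\overline\Phi_{\omega_b}\le\sum_I\E F_I$. Here $F_I$ is the maximum of the charge, weighted by winding number, enclosed between the side over $I$ and its perturbation.

Let $\tilde p$ be the velocity of this side, and put $r=r_I$, $\theta=r/(|\tilde p|+r)$ and $q_I^2=(|\tilde p|+r)r$. Divide the tangential coordinate by $(|\tilde p|+r)\ell_b$ and the normal one by $r\ell_b$. The intensity becomes $q_I^2\ell_b^2$, and the perturbed side becomes
\[
x\mapsto\left((1-\theta)x+\theta\phi_1(x),\ \phi_2(x)\right).
\]
The winding numbers are signed sums of at most $K$ indicators of triangles, so~\eqref{VC} gives $\E F_I\le C_Kq_I\ell_b$. As $\theta\to0$ they converge in $L^2$, uniformly, to the signed regions under graphs of $\mathcal H_K$. By the limit theorem of Section~\ref{secblock}, for $\eta$ small and then $L$ large,
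\[
\E F_I\le\sqrt2\,(A_K+1)\,q_I\ell_b\qquad\text{if }|\tilde p|\ge\eta\text{ and }r\le\eta^2 .
\]
Indeed, in this case $\theta\le\eta$ and $q_I^2\ell_b^2\ge\eta\sigma\log L\to\infty$.

\medskip\noindent{\em Summation.}\\
The other cells satisfy $q_I\le\sqrt{\eta r_I}+C_\eta r_I$. Since $\sum_b\av{r_b}\le C\sqrt J$, they contribute at most $C_K\Lambda(\sqrt\eta J^{3/4}+C_\eta\sqrt J)$ in total.

For all cells, $q_b\le\sqrt{|p_b|s_b}+C(s_b+\sqrt\sigma)$. The levels with $\ell_b>L$ have $|p_b|\le2L/\ell_b$, so they add only $O(1)$ to $\sum_b\langle\sqrt{|p_b|s_b}\rangle$. At most $J+1$ levels remain. Jensen's inequality gives $\av{|p_{b+1}|^4}\ge\av{|p_b|^4}+2\av{|p_b|^2s_b^2}$, hence $\sum_b\av{|p_b|^2s_b^2}\le1/2$. By H\"older's inequality,
\[
\sum_{b<J'}\av{q_b}\le\left(2^{-1/4}+C/K+o(1)\right)J^{3/4}.
\]
The index $\omega_b$ is described as before, by at most $3K^b$ integers; the last side is determined by the others. The total variation of the velocities has the additional term $|p_0|\le1$, which leaves the bound $\sum_b\nu_b\le CK^3J$ unchanged. So~\eqref{cost} and~\eqref{errors} hold with $\Lambda$ in place of $L$. Finally $g_0$ is deterministic, so that $\E\,\xi(u_{g_0})=0$. For $\eta$ small and $L$ large one obtains
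\[
\E Z\le\Lambda J^{3/4}\left(2^{1/4}A_K+C\sqrt{\log K}\right).
\]
By Theorem~\ref{main}, this is at most $(1+\eps/2)\tau\Lambda$ if $K$ is large.
\end{proof}

\subsection{A Domain with a Large Charge}
\begin{prop}\label{koch}
With overwhelming probability there is a simple polygon in $Q$, with sides of length at least $\log L$, whose interior $S$ and perimeter $\Lambda$ satisfy $\xi(S)>(1-\eps)\tau\Lambda$.
\end{prop}
\begin{proof}
Fix $\delta>0$ and $K\ge4$. Now let $\ell_b=L/4K^b$, let $J$ be the last level such that $\ell_J\ge\log L$, and define $\lambda_b$ by~\eqref{param}.

Rescale the functions of $\mathcal F_{K-2}$ to $[1/K,1-1/K]$, keeping their energy, and extend them by $0$. This gives a set $\mathcal F\subset\mathcal H_K$ for which
\[
A:=\E\max_{\mathcal F}G=(1-2/K)^{3/4}A'_{K-2}.
\]
Hence $A\sim\aaa(\log K)^{3/4}$ as $K\to\infty$.

Start from the centered square $S_0$ of side $L/4$, and put $r_b=(2(b+\delta J))^{-1/2}$. At level $b<J$, replace each side, of length $\ell$ say, by the graph of $r_b\ell\phi$ drawn over it. The function $\phi\in\mathcal F$ is chosen to maximize the enclosed charge. Let $S_b$ be the resulting domain and $\Lambda_b$ its perimeter. The sides at level $b$ have length at least $\ell_b$.

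Attach to each side the rhombus which has this side as long diagonal and half-angle $\pi/8$. If $r_b$ were $0$, the $K$ new rhombi would lie in the old one and have disjoint interiors. The first and the last do not move when $r_b>0$. The others are at positive distance from the old boundary, and consecutive ones meet only at a vertex. Both properties therefore persist for small $r_b$. For large $L$, the polygons are thus simple and lie in $Q$, and the changes made at one level take place in disjoint rhombi.

Write $\ell_I$ for the lengths of the sides at level $b$. One has
\[
\sum_I\ell_I^2\le L\ell_b\prod_{c<b}(1+r_c^2)\le C_\delta L\ell_b .
\]
For a fixed value of $S_b$, the gain at level $b$ is therefore $C_\delta r_bL\ell_b$-local. The index $S_b$ can be given the cost $CK^b\log K$. As in Proposition~\ref{lower},
\[
\E\,\xi(S_J)\ge\sqrt2\,(A+o(1))\sum_{b<J}\sqrt{r_b}\;\E\Lambda_b-C_\delta LJ^{3/4}\sqrt{\log K}.
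\]
Since $\Lambda_{b+1}\le(1+r_b^2/2)\Lambda_b$, one gets
\[
\Lambda_J\le(1+o(1))\left(\frac{(1+\delta)J}{b+\delta J}\right)^{1/4}\Lambda_b .
\]
Hence $\sqrt{r_b}\,\Lambda_b\ge(1-o(1))(2(1+\delta)J)^{-1/4}\Lambda_J$. Also $\Lambda_J\ge L$. Taking $\delta$ small, then $K$ large, then $L$ large, gives $\E\,\xi(S_J)\ge(1-\eps/2)\,\tau\,\E\Lambda_J$.

The maximum of $\xi(S)-(1-\eps)\tau\Lambda$ over all possible values of $S_J$ has therefore a mean of at least $\eps\tau L/2$. It is $2L^2$-local, and~\eqref{tail} concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{minimax}}
Condition on $\Pi^+(Q)=\Pi^-(Q)=n$, and assume that $\Omega_0$ and the events of Propositions~\ref{iso} and~\ref{koch} hold.

\medskip\noindent{\em Lower bound.}\\
Let $S$ be given by Proposition~\ref{koch} and let $r=(1-3\eps)\tau$. The points outside $S$ within distance $r$ of $S$ are covered by a rectangle of width $r$ on each side, and a disc of radius $r$ at each vertex. One has $\ell_*=o(r)$, and $r$ is negligible compared with the length of a side. On $\Omega_0$, this set contains at most $(1+\eps+o(1))r\Lambda<\xi(S)$ particles ``$-$''. So the ``$+$'' of $S$ cannot all be matched within distance $r$.

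\medskip\noindent{\em Upper bound.}\\
Let $X$ be a non-empty set of ``$+$'', and let $S_t$ be the set of points of $Q$ within distance $t$ of $X$. For almost every $t$, the boundary of $S_t$ inside $Q$ consists of finitely many disjoint simple loops and arcs with endpoints on $\partial Q$. Let $\Lambda_t$ be their total length.

Each of these curves bounds an elementary domain, because the shorter path along $\partial Q$ between two of its points is at most twice their distance. On $Q$, the indicator of $S_t$ is a constant plus a signed sum of the indicators of these domains. Since $\int_Q(f^+-f^-)=0$, Proposition~\ref{iso} gives
\[
\int_{S_t}(f^+-f^-)\le(1+\eps)\,\tau\Lambda_t .
\]
Put $r=\tau(1+\eps)/(1-\eps)$ and, for $0\le\theta\le1$, with $t=2\ell_*+\theta r$,
\[
\varphi(\theta)=\int_{S_t}\left((1-\theta)f^++\theta f^-\right).
\]
By the coarea formula, $\varphi$ is absolutely continuous and
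\[
\varphi'(\theta)\ge r(1-\eps)\Lambda_t-(1+\eps)\tau\Lambda_t=0 .
\]
Now $\varphi(0)\ge|X|$, while $\varphi(1)$ is at most the number of ``$-$'' of $Q$ within distance $r+4\ell_*$ of $X$. By Hall's theorem, there is a perfect matching within this distance.

\medskip
Both bounds hold with overwhelming probability, and $\eps$ is arbitrary. The Borel--Cantelli lemma gives the almost sure statement, and the bound $D_n\le\sqrt2$ gives that for the mean. \qed

\end{document}
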